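\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\newtheorem{clm}{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\title{\bfseries Crossings, welding, and mode locking for circle homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be an arbitrary orientation preserving homeomorphism of the circle. We prove that $f+t$ has rational rotation number for almost every $t$ whenever $f$ is singular or fails to be symmetric. The first case answers a question of Downarowicz, Mauldin and Warnock on random circle homeomorphisms. The second extends \'Swi\k{a}tek's theorem on full mode locking to all $C^{1+\alpha}$ homeomorphisms with a critical point, flat or not. We also show that Denjoy's theorem holds almost everywhere with no smoothness at all: for almost every $t$, the map $f+t$ either has a periodic orbit or is conjugate to a rotation by an absolutely continuous homeomorphism with square integrable derivative.
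\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the rotation numbers of the translates $f+t$ of a circle homeomorphism $f$. For a smooth diffeomorphism, they are irrational for a set of $t$ of positive measure. Our main result goes in the opposite direction: this behavior forces $f$ to be regular at small scales, near every point. It applies to maps for which no distortion estimates are available, such as random homeomorphisms and maps with flat critical points.

\paragraph{Mode locking.}
We represent an orientation preserving homeomorphism of $\T=\R/\Z$ by a lift, that is, an increasing homeomorphism $f:\R\to\R$ with $f(x+1)=f(x)+1$. Let $\rho(t)$ be the rotation number of $f_t:=f+t$, and set
$$E:=\{t\in\R:\rho(t)\notin\mathbb{Q}\}.$$
The family is \emph{fully locked} if $E$ has Lebesgue measure zero. Two kinds of behavior are classical:
\begin{itemize}[topsep=1mm,itemsep=0mm]
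\item $E$ has positive measure if $f$ is a sufficiently smooth diffeomorphism \cite{Arnold,Herman};
\item the family is fully locked if $f$ is smooth with non-flat critical points \cite{Swiatek}, or is piecewise smooth with one break in its derivative \cite{KV}.
\end{itemize}
Which features of $f$ are responsible for full locking? Call $f$ \emph{singular} if $f'=0$ almost everywhere. Following \cite{GS}, call $f$ \emph{symmetric} if
$$\frac{f(x+s)-f(x)}{f(x)-f(x-s)}\longrightarrow1\qquad\text{as }s\to0,\text{ uniformly in }x.$$
Every $C^1$ diffeomorphism is symmetric. We prove:

\begin{thm}\label{main}
Let $f$ be an orientation preserving circle homeomorphism. If $f$ is singular, or if $f$ is not symmetric, then $f+t$ has rational rotation number for almost every $t$.
\end{thm}

\paragraph{The typical irrational parameter.}
Along the way we determine the dynamics at almost every point of $E$, whatever $f$ may be. For $t\in E$, let $h_t$ be the monotone semiconjugacy from $f_t$ to the rotation by $\rho(t)$, normalized by $h_t(0)=0$.

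\begin{thm}\label{typical}
Let $f$ be an orientation preserving circle homeomorphism. For almost every $t\in E$, the number $\rho(t)$ is Diophantine, $h_t$ is an absolutely continuous homeomorphism, and
$$\int_0^1h_t'(x)^2\,dx=\rho'(t)<\infty .$$
\end{thm}

Thus in every family $f+t$ the Denjoy counterexamples occupy a set of parameters of measure zero.

\paragraph{Scheme of the proof.}
We never follow the distortion of $f$ along an orbit. We compare different parameters instead, in four steps.
\begin{enumerate}[topsep=1mm,itemsep=0mm]
\item Draw the orbits of the maps $f_t$ as straight segments in a strip, with slope depending on $t$. Orbits for $t<t'$ cross at the rate $\rho(t')-\rho(t)$ (Lemma~\ref{crossing}). This bounds the $L^2$ norm of an average of invariant measures, and settles the singular case.
\item For complex $t$, glue a strip to itself by a piecewise linear approximation of $f+t$ to get a torus. The $L^2$ bound implies that, as $t$ approaches a typical point of $E$, the seam of the torus converges to a straight line (Proposition~\ref{boundary}).
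\item If $E$ has positive measure, this convergence lets us pass to the limit in the approximation. We obtain curves $\Gamma_t$ which weld $f$ and move holomorphically with $t$ (Proposition~\ref{welding}).
\item A harmonic measure estimate shows that above a density point of $E$ the curve $\Gamma_t$ is almost straight at all scales simultaneously (Proposition~\ref{flat}). This forces $f$ to be symmetric.
\end{enumerate}

\paragraph{Random homeomorphisms.}
Dubins and Freedman \cite{DF} construct a random homeomorphism $f$ of $[0,1]$ as follows. Choose $f(1/2)$ uniformly in $(0,1)$. Then, recursively and independently, choose the value at the midpoint of each dyadic interval uniformly between the values at its endpoints. Downarowicz, Mauldin and Warnock \cite{DMW} composed this map with an independent, uniformly distributed rotation. They showed that every rational rotation number has positive probability, and left open whether the rotation number is almost surely rational.

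\begin{cor}\label{random}
The random circle homeomorphism of Downarowicz, Mauldin and Warnock has a periodic orbit almost surely.
\end{cor}

\paragraph{Critical points and breaks.}
Since symmetry is a uniform condition, it can be violated at a single point. The next statement assumes nothing about $f$ away from that point.

\begin{cor}\label{local}
The family $f+t$ is fully locked if there is a point $x_0$ at which one of the following holds:
\begin{enumerate}[label=\normalfont(\arabic*),topsep=1mm,itemsep=0mm]
\item $\log\bigl(f(x_0+s)-f(x_0)\bigr)/\log s$ does not tend to $1$ as $s\to0^+$;
\item the two one-sided derivatives of $f$ exist and are different.
\end{enumerate}
In particular, it is fully locked if $f$ is $C^{1+\alpha}$ for some $\alpha>0$ and is not a diffeomorphism.
\end{cor}

The critical set in the last assertion may be infinite, and the critical points may be flat. In this generality even Denjoy's theorem fails, already in class $C^\infty$ \cite{Hall}. Together with \cite{Herman}, the corollary shows that a $C^\infty$ circle homeomorphism gives a fully locked family if and only if it has a critical point.

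We do not claim a converse to Theorem~\ref{main}, and our argument does not decide the following.

\begin{ques}
If $E$ has positive measure, must $f$ be bi-Lipschitz?
\end{ques}

\paragraph{Notes and references.}
Full locking for critical circle maps was observed numerically in \cite{JBB} and proved by \'Swi\k{a}tek \cite{Swiatek}. His proof, like that of Khanin and Vul \cite{KV}, controls the distortion of high iterates. For $C^2$ diffeomorphisms, Tsujii \cite{Tsujii} showed that $\rho(t)$ is rational or Diophantine for almost every $t$; see also \cite{Matsumoto} for lower bounds on the growth of $\rho$. The formula for $\rho'$ in Theorem~\ref{typical} is classical at parameters where the conjugacy is smooth \cite{Herman}. A general account of random circle maps is given in \cite{Triestino}.

Three ideas are borrowed from elsewhere. Estimating an $L^2$ norm by counting pairwise crossings of segments is C\'ordoba's method for the Kakeya problem \cite{Cordoba}. The tori of \S\ref{sec:tori} are those of Arnold's construction of the complex rotation number, whose boundary behavior was studied for analytic diffeomorphisms by Buff and Goncharuk \cite{BG}. Deducing asymptotic rigidity from boundary values on a set of positive measure is patterned on the theory of Kotani and Remling for Jacobi matrices \cite{Kotani,Remling}.

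\section{Background}\label{sec:background}
Here we fix notation and state the classical results that we use. We write $|A|$ for Lebesgue measure and $\HH$ for the upper half plane.

\paragraph{Rotation numbers.}
The function $\rho$ is continuous and nondecreasing. For $t\in E$, the map $f_t$ has a unique invariant probability measure $\mu_t$ on $\T$, which we also regard as a periodic measure on $\R$. It has no atoms, and $f_t$ is minimal on its support. The semiconjugacy $h_t$ is the primitive of $\mu_t$ vanishing at $0$, and
\begin{equation}\label{semi}
h_t(x+1)=h_t(x)+1,\qquad h_t(f(x)+t)=h_t(x)+\rho(t),\qquad \rho(t)=\int_\T(f_t(x)-x)\,d\mu_t(x).
\end{equation}
By uniqueness, $t\mapsto\mu_t$ is weakly continuous on $E$. See \cite[Ch.~11]{KH}.

\paragraph{Functions omitting two values.}
By the theorems of Montel and Hurwitz, every sequence of holomorphic maps $\HH\to\C\setminus\{0,1\}$ has a subsequence converging locally uniformly, either to another such map or to one of the constants $0,1,\infty$. By Lindel\"of's theorem, a vertical limit of such a map at a real point is also a nontangential limit. By the Lusin--Privalov theorem, a holomorphic function on $\HH$ with nontangential limit $0$ on a set of positive measure vanishes identically (see \cite{CL,Pommerenke}). Together the last two give:

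\begin{thm}\label{privalov}
Let $D$ be a holomorphic map $\HH\to\C\setminus\{0,1\}$, or a constant in $\C\cup\{\infty\}$. If $D(t+i\delta)\to0$ as $\delta\to0^+$ for all $t$ in a set of positive measure, then $D\equiv0$.
\end{thm}

The modular function $\lambda:\HH\to\C\setminus\{0,1\}$ is a universal covering. It maps the imaginary axis onto $(0,1)$, and $\lambda(i)=1/2$. The hyperbolic metric of $\C\setminus\{0,1\}$ is bounded below by a positive multiple of the spherical metric.

\paragraph{Quasiconformal maps.}
We need the following facts; see \cite{AB,Ahlfors}.
\begin{itemize}[topsep=1mm,itemsep=0mm]
\item A Beltrami coefficient on $\C$ of norm less than $1$ has a unique quasiconformal solution $w$ fixing $0$ and $1$. If the coefficient depends holomorphically on a parameter, so does $w(z)$, and $w(z)$ is jointly continuous.
\item The $K$-quasiconformal homeomorphisms of $\C$ fixing $0$ and $1$ form a compact family.
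\item Suppose a Jordan curve through $\infty$ satisfies $|b-a|\le2|c-a|$ whenever $b$ lies on the finite arc between $a$ and $c$. Then a conformal map from $\HH$ onto either side of the curve, fixing $\infty$, extends to a $K$-quasiconformal homeomorphism of $\C$, with $K$ universal.
\end{itemize}

\paragraph{Traces and logarithmic energy.}
The boundary values of a periodic $W^{1,2}$ function on a horizontal strip belong to $H^{1/2}(\T)$. Conversely, the Dirichlet energy of a periodic harmonic function on the strip is bounded by a constant times the sum of the squared $H^{1/2}$ norms of its boundary values. If $u$ is a primitive of a probability measure $\sigma$ on $\T$, then the squared $H^{1/2}$ seminorm of $u(x)-x$ is a fixed multiple of
\begin{equation}\label{logenergy}
\sum_{k\ge1}\frac{|\hat\sigma(k)|^2}{k}=\iint L(x,x')\,d\sigma(x)\,d\sigma(x'),\qquad L(x,x'):=-\log|2\sin\pi(x-x')|.
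\end{equation}

\section{Crossings and invariant densities}\label{sec:crossing}
The goal of this section is to show that $\mu_t$ has a square integrable density for almost every $t\in E$. We begin with a formula for the increments of $\rho$.

\begin{lm}\label{crossing}
If $t<t'$ belong to $E$ and $\epsilon=t'-t$, then
$$\rho(t')-\rho(t)=\int_\T\mu_t([x'-\epsilon,x'])\,d\mu_{t'}(x').$$
\end{lm}
\begin{proof}
The function $h_t(x)-x$ is continuous and periodic, and $\mu_{t'}$ is $f_{t'}$-invariant. Hence \eqref{semi} gives
$$\rho(t')=\int_\T\bigl(h_t(f_{t'}(x))-h_t(x)\bigr)\,d\mu_{t'}(x).$$
Now substitute $h_t(x)=h_t(f_{t'}(x)-\epsilon)-\rho(t)$, and use invariance to replace $f_{t'}(x)$ by $x'$.
\end{proof}

\paragraph{Averaging over parameters.}
Fix $t_0\in\R$ and $r>0$. Let $\nu$ be a probability measure with bounded density, concentrated on $E\cap[t_0-r,t_0+r]$. For $x\in\R$ and $0\le y\le1$, define
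\begin{equation}\label{U}
U(x,y):=\int h_t\bigl(x+y(t-t_0)\bigr)\,d\nu(t),\qquad
Q(\nu):=\iint\frac{\rho(t')-\rho(t)}{t'-t}\,d\nu(t)\,d\nu(t').
\end{equation}
The function $U$ is continuous, and nondecreasing in $x$. The proof of Lemma~\ref{window} below shows that $Q(\nu)$ is finite.

\begin{prop}\label{L2}
The distributional derivatives of $U$ on $\R\times(0,1)$ are functions, and
$$\int_0^1\!\!\int_0^1(\partial_xU)^2\,dx\,dy\le Q(\nu),\qquad|\partial_yU|\le r\,\partial_xU .$$
\end{prop}
\begin{proof}
For each $t$, the $x$-derivative of the integrand of $U$ is a positive measure, and its $y$-derivative is $(t-t_0)$ times that measure. So the second inequality holds in the sense of measures, and it remains to prove the first.

Fix $0<a<1/2$. For $\eta>0$ put $V_\eta(x,y)=(U(x+\eta,y)-U(x,y))/\eta$ and $k_\eta(u)=\eta^{-2}\max(\eta-|u|,0)$. Expanding the square gives
$$\int_a^{1-a}\!\!\int_0^1V_\eta^2\,dx\,dy=\iint N_\eta(t,t')\,d\nu(t)\,d\nu(t'),$$
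where $N_\eta$ is the symmetric function
$$N_\eta(t,t')=\int_{x'\in[0,1)}\int_{x\in\R}\int_a^{1-a}k_\eta\bigl(x'-x-y(t'-t)\bigr)\,dy\,d\mu_t(x)\,d\mu_{t'}(x').$$

Suppose first that $\epsilon=t'-t\ge\eta/a$. The innermost integral is at most $1/\epsilon$, because $\int k_\eta=1$. It vanishes unless $x'-x$ lies in $[a\epsilon-\eta,(1-a)\epsilon+\eta]\subset[0,\epsilon]$. By Lemma~\ref{crossing},
$$N_\eta(t,t')\le\frac{\rho(t')-\rho(t)}{t'-t}.$$
So the pairs with $|t'-t|\ge\eta/a$ contribute at most $Q(\nu)$.

Suppose next that $|t'-t|<\eta/a$. The innermost integral is at most $1/\eta$, and vanishes unless $|x'-x|\le2\eta/a$. If $M$ bounds the density of $\nu$, these pairs contribute at most
$$\frac{2M}{a}\int\sup_{x'}\mu_t\bigl([x'-2\eta/a,\,x'+2\eta/a]\bigr)\,d\nu(t).$$
As no $\mu_t$ has an atom, this tends to $0$ with $\eta$, by dominated convergence.

Since $V_\eta\to\partial_xU$ as distributions, $\partial_xU$ is a function on $\T\times(a,1-a)$ whose squared $L^2$ norm is at most $Q(\nu)$. Finally let $a\to0$.
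\end{proof}

Call $t_0\in E$ \emph{regular} if it is a density point of $E$ at which $\rho$ has a finite derivative. Almost every point of $E$ is regular. For such a point, let $\nu_r$ be normalized Lebesgue measure on $E\cap[t_0-r,t_0+r]$.

\begin{lm}\label{window}
If $t_0$ is regular, then $\limsup_{r\to0}Q(\nu_r)\le\rho'(t_0)$.
\end{lm}
\begin{proof}
Let $W=[t_0-r,t_0+r]$ and $\rho_r(u)=(\rho(t_0+ru)-\rho(t_0))/r$. By Tonelli's theorem,
$$\int_W\!\int_W\frac{\rho(t')-\rho(t)}{t'-t}\,dt\,dt'=r^2\int_{-1}^1\kappa\,d\rho_r,\qquad
\kappa(u):=2\int_{-1}^u\!\int_u^1\frac{db\,da}{b-a}.$$
The function $\kappa$ is continuous on $[-1,1]$, and taking $\rho_r(u)=u$ shows that $\int\kappa(u)\,du=4$. As $r\to0$, the monotone functions $\rho_r$ converge uniformly on $[-1,1]$ to $\rho'(t_0)u$. So the double integral is $(4\rho'(t_0)+o(1))r^2$. Its integrand is nonnegative and $|E\cap W|=(2+o(1))r$, which proves the lemma.
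\end{proof}

\begin{thm}\label{density}
For almost every $t\in E$, the function $h_t$ is absolutely continuous and $\|h_t'\|_{L^2(\T)}^2=\rho'(t)$.
\end{thm}
\begin{proof}
Let $t_0$ be regular, and form $U$ with $\nu=\nu_r$. The probability density $\int_0^1\partial_xU\,dy$ on $\T$ has squared $L^2$ norm at most $Q(\nu_r)$. As a measure, it is an average of translates by at most $r$ of measures $\mu_t$ with $t\in E$ and $|t-t_0|\le r$. So it converges weakly to $\mu_{t_0}$ as $r\to0$. By Lemma~\ref{window}, $\mu_{t_0}$ has a density $h_{t_0}'$, and
$$1\le\|h_{t_0}'\|_2^2\le\rho'(t_0).$$

For the reverse inequality, let $t<t'$ be regular. Lemma~\ref{crossing} and the Cauchy--Schwarz inequality give
$$\frac{\rho(t')-\rho(t)}{t'-t}\le\|h_t'\|_2\,\|h_{t'}'\|_2\le\|h_t'\|_2\sqrt{\rho'(t')}.$$
The measurable function $\rho'$ is approximately continuous almost everywhere. So for almost every regular $t$ we may let $t'\downarrow t$ through regular points with $\rho'(t')\to\rho'(t)$. This yields $\rho'(t)\le\|h_t'\|_2^2$.
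\end{proof}

From now on, a \emph{good} parameter is a regular point of $E$ at which the conclusion of Theorem~\ref{density} holds.

\begin{cor}\label{nonsingular}
Let $t$ be good, and let $J$ be a bounded interval with $\mu_t(J)>0$. Then $f'>0$ on a subset of $J$ of positive measure. In particular, $|E|=0$ if $f$ is singular.
\end{cor}
\begin{proof}
Otherwise $A=\{x\in J:f'(x)=0\}$ has full Lebesgue measure in $J$, while $|f(A)|=0$. Since $\mu_t$ is absolutely continuous and invariant, $\mu_t(J)=\mu_t(A)=\mu_t(f_t(A))=0$, a contradiction.
\end{proof}

\section{Tori and their seams}\label{sec:tori}
We now let $t$ be complex. In this section we attach a torus to each piecewise linear approximation of $f+t$, and describe how it degenerates near a good parameter.

\paragraph{The tori.}
Let $g_n$ be the homeomorphism which agrees with $f$ on $2^{-n}\Z$ and is affine in between. Then $g_n\to f$ uniformly and $g_n'\to f'$ almost everywhere. For $t\in\HH$ let $S_t=\{0\le\im z\le\im t\}$. The formula
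$$P(x+iy)=(1-y)x+y\,(g_n(x)+t)$$
defines a bi-Lipschitz homeomorphism from $\{0\le y\le1\}$ onto $S_t$. Its Beltrami coefficient is $(P_x+iP_y)/(P_x-iP_y)$, where
$$P_x=1-y+yg_n'(x)>0,\qquad P_y=g_n(x)-x+t\in\HH.$$
This coefficient has norm less than $1$ and is holomorphic in $t$. Extend it to $\C$ with periods $1$ and $i$, and let $w$ be the solution fixing $0$ and $1$. Then $w(z+1)=w(z)+1$ and $w(z+i)=w(z)+\tau_n(t)$ for some $\tau_n(t)\in\HH$.

The map $\psi_{n,t}:=w\circ P^{-1}$ is continuous and injective on $S_t$, and conformal in its interior. It satisfies
\begin{equation}\label{glue}
\psi_{n,t}(0)=0,\qquad\psi_{n,t}(z+1)=\psi_{n,t}(z)+1,\qquad\psi_{n,t}(g_n(x)+t)=\psi_{n,t}(x)+\tau_n(t)\quad(x\in\R).
\end{equation}
The translates of $\psi_{n,t}(S_t)$ by multiples of $\tau_n(t)$ tile the plane, and the image of one period of the strip has area $\im\tau_n(t)$. Both $\tau_n(t)$ and, for real $x$, the point $\psi_{n,t}(x)=w(x)$ are holomorphic in $t$. We call $\psi_{n,t}(\R)$ the \emph{seam}.

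\paragraph{The area of a torus.}
We will use $U$ as a test function. The next lemma allows us to adapt it to $g_n$.

\begin{lm}\label{interpolation}
Let $u$ be continuous and nondecreasing, with $u(x+1)=u(x)+1$ and $u(x)-x\in H^{1/2}(\T)$. Let $u_n$ be its piecewise linear interpolations along a sequence of periodic partitions with mesh tending to $0$. Then $u_n-u\to0$ uniformly and in $H^{1/2}(\T)$.
\end{lm}
\begin{proof}
Uniform convergence is clear, so it suffices to prove that the energies \eqref{logenergy} converge. With $\sigma=du$, the energy of $du_n$ is $\iint L_n\,d\sigma\,d\sigma$. Here $L_n(x,x')$ is the mean of $L$ over $I\times I'$, where $I\ni x$ and $I'\ni x'$ are cells of the $n$-th partition.

Put $d=\max(|I|,|I'|,\dist(I,I'))$, with distances measured on $\T$. This mean is at most $\log(1/d)+C$, while $\dist(x,x')\le3d$. Therefore $-\log2\le L_n\le L+C'$. Also $L_n\to L$ off the diagonal, which is $\sigma\otimes\sigma$-null. The claim follows by dominated convergence.
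\end{proof}

\begin{lm}\label{area}
If $t_0$ is good, then
$$\limsup_{\delta\to0}\,\limsup_{n\to\infty}\frac{\im\tau_n(t_0+i\delta)}{\delta}\le\rho'(t_0),\qquad
\lim_{\delta\to0}\,\limsup_{n\to\infty}|\tau_n(t_0+i\delta)-\rho(t_0)|=0.$$
\end{lm}
\begin{proof}
Fix $\delta$, and let $t=t_0+i\delta$, $\nu=\nu_{\delta^2}$ and $\bar\rho=\int\rho\,d\nu$. Define $F$ on $S_t$ by $F(x+i\delta y)=U(x,y)$, with $U$ as in \eqref{U}. By \eqref{semi},
$$F(z+1)=F(z)+1,\qquad F(f(x)+t)=F(x)+\bar\rho\quad(x\in\R).$$
By Proposition~\ref{L2}, the Dirichlet energy of $F$ over one period is at most $\delta(1+\delta^2)Q(\nu)$.

Interpolate $F$ linearly along $2^{-n}\Z$ on the bottom edge of $S_t$, and along $f(2^{-n}\Z)+t$ on the top edge. Add to $F$ the periodic harmonic function that produces these new boundary values, and call the result $F_n$. Then
$$F_n(g_n(x)+t)=F_n(x)+\bar\rho,$$
and by Lemma~\ref{interpolation} the energy of $F_n$ tends to that of $F$.

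It follows that $F_n\circ\psi_{n,t}^{-1}$ extends to a continuous function on $\C$ which increases by $1$ and $\bar\rho$ under translation by $1$ and $\tau_n=\tau_n(t)$. The extension is in $W^{1,2}_{\rm loc}$: this is clear for its composition with $w$, and $w$ is quasiconformal. Among functions with these periods, the linear one has least energy on a fundamental domain. By conformal invariance of energy,
$$\limsup_{n\to\infty}\left(\im\tau_n+\frac{(\re\tau_n-\bar\rho)^2}{\im\tau_n}\right)\le\delta(1+\delta^2)\,Q(\nu_{\delta^2}).$$
Both assertions now follow from Lemma~\ref{window}, as $\bar\rho\to\rho(t_0)$ when $\delta\to0$.
\end{proof}

\paragraph{Convergence of the seams.}
The constant in Lemma~\ref{area} matches the one in Theorem~\ref{density}. We use this to identify the limit of the seams.

\begin{prop}\label{boundary}
If $t_0$ is good, then
$$\lim_{\delta\to0}\,\limsup_{n\to\infty}\,\sup_{x\in\R}|\psi_{n,t_0+i\delta}(x)-h_{t_0}(x)|=0.$$
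\end{prop}
\begin{proof}
Write $h=h_{t_0}$ and $\mu=\mu_{t_0}$. Suppose the statement fails. By Lemma~\ref{area}, we can choose $\delta_j\to0$ and $n_j\to\infty$ so that the supremum stays bounded away from $0$, while
$$\im\tau_j\le(\rho'(t_0)+o(1))\,\delta_j,\qquad\tau_j\to\rho(t_0).$$
Here $\tau_j$, $\psi_j$ and $G_j$ stand for $\tau_{n_j}(t_0+i\delta_j)$, $\psi_{n_j,t_0+i\delta_j}$ and $g_{n_j}+t_0$. Thus $\psi_j(G_j(x)+i\delta_j)=\psi_j(x)+\tau_j$, and $G_j\to f_{t_0}$ uniformly.

The integral of $|\psi_j'|^2$ over one period of the strip is $\im\tau_j$. So there is a height $y_j\in(0,\delta_j)$ with
$$\int_0^1|\psi_j'(x+iy_j)|^2\,dx\le\rho'(t_0)+o(1).$$
Put $c_j=\psi_j(iy_j)$ and $\varphi_j(x)=\psi_j(x+iy_j)-c_j$. After passing to a subsequence, $\varphi_j$ converges uniformly to an absolutely continuous function $\varphi$, with
$$\varphi(0)=0,\qquad\varphi(x+1)=\varphi(x)+1,\qquad\int_0^1|\varphi'|^2\le\rho'(t_0).$$

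Let $\ell_j(x)=\int_0^{\delta_j}|\psi_j'(x+iy)|\,dy$ be the length of the image of the vertical segment over $x$. Then $\int_0^1\ell_j^2\le\delta_j\im\tau_j=O(\delta_j^2)$. Hence the set $B_j=\{\ell_j>\sqrt{\delta_j}\}$ has measure $O(\delta_j)$ in each period. Call $x$ a \emph{$j$-passage} if neither $x$ nor $G_j(x)$ lies in $B_j$.

\begin{clm}\label{passage}
A bounded interval $J$ with $\mu(J)>0$ contains a $j$-passage for all large $j$.
\end{clm}
By Corollary~\ref{nonsingular} and the almost everywhere convergence $g_n'\to f'$, there is $c>0$ such that $A_j=\{x\in J:G_j'(x)\ge c\}$ has measure at least $c$ for large $j$. The points of $A_j$ lying in $B_j$, or mapped into $B_j$ by $G_j$, have total measure $O(\delta_j)$. The remaining points are $j$-passages.

\begin{clm}
We have $\varphi=h$.
\end{clm}
At a $j$-passage $x$, the gluing relation gives
$$|\varphi_j(G_j(x))-\varphi_j(x)-\tau_j|\le2\sqrt{\delta_j}.$$
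By Claim~\ref{passage}, every point of the support $K$ of $\mu$ is a limit of $j$-passages. So $\varphi\circ f_{t_0}=\varphi+\rho(t_0)$ on $K$. The continuous periodic function $\varphi-h$ is therefore invariant on the minimal set $K$, and so is constant there. It follows that $\varphi'=h'$ almost everywhere on $K$. Because $t_0$ is good,
$$\int_{K\cap[0,1]}|\varphi'|^2=\int_0^1(h')^2=\rho'(t_0)\ge\int_0^1|\varphi'|^2 .$$
Hence $\varphi'=0=h'$ almost everywhere off $K$ as well. Since $\varphi(0)=h(0)$, the claim follows.

\medskip
It remains to pass from the height $y_j$ to the seam. Fix $N\ge1$. For large $j$, Claim~\ref{passage} provides $j$-passages $x_k$, for $k\in\Z$, with $x_{k+N}=x_k+1$ and
$$k/N<h(x_k)<(k+\tfrac12)/N .$$
Consider the two closed topological disks
$$\psi_j\bigl([x_k,x_{k+1}]+i[0,y_j]\bigr)\qquad\text{and}\qquad\psi_j\bigl([G_j(x_k),G_j(x_{k+1})]+i[y_j,\delta_j]\bigr)-\tau_j .$$
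They lie in adjacent tiles and meet along the arc $\psi_j([x_k,x_{k+1}])$, so their union is a closed disk containing that arc.

The boundary of the union consists of four images of vertical segments, each of length at most $\sqrt{\delta_j}$, and the two arcs
$$c_j+\varphi_j([x_k,x_{k+1}])\qquad\text{and}\qquad c_j+\varphi_j([G_j(x_k),G_j(x_{k+1})])-\tau_j .$$
As $\varphi_j\to h$ and $h\circ G_j-\tau_j\to h$ uniformly, this boundary lies within $2/N+o(1)$ of $c_j+h(x_k)$. The disk lies in the convex hull of its boundary. We conclude that
$$\limsup_j\,\sup_{x\in\R}|\psi_j(x)-c_j-h(x)|\le4/N .$$
Since $N$ is arbitrary, $\psi_j-c_j\to h$ uniformly on $\R$. Evaluating at $0$ shows that $c_j\to0$. This contradicts the choice of the sequence.
\end{proof}

\section{The welding curves}\label{sec:welding}
Throughout this section we assume that $|E|>0$. We first remove the approximation, then show that the limiting seams are nearly straight, and finally prove Theorem~\ref{main}.

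\begin{prop}\label{welding}
There are numbers $\tau(t)$ and continuous maps $\psi_t:S_t\to\C$, for $t\in\HH$, with the following properties.
\begin{enumerate}[label=\normalfont(\arabic*),topsep=1mm,itemsep=0mm]
\item $\psi_t(z+1)=\psi_t(z)+1$, and $\psi_t(f(x)+t)=\psi_t(x)+\tau(t)$ for real $x$.
\item $\psi_t(x)$ is continuous on $\HH\times\R$ and holomorphic in $t$.
\item If $t_0$ is good, then $\psi_{t_0+i\delta}\to h_{t_0}$ uniformly on $\R$ as $\delta\to0$.
\item $\psi_t$ is conformal in the interior of $S_t$, and the image of the interior misses both $\Gamma_t:=\psi_t(\R)$ and $\Gamma_t+\tau(t)$.
\item $\psi_t$ is injective on $\R$.
\end{enumerate}
Moreover, for every nondegenerate interval $I$ we have $\mu_t(I)>0$ for almost every $t\in E$.
\end{prop}
\begin{proof}
If $a<b<a+1$, then by \eqref{glue} and injectivity, the holomorphic function $t\mapsto\psi_{n,t}(b)-\psi_{n,t}(a)$ omits $0$ and $1$. Consider a sequence of such functions with $n\to\infty$ and $b-a\to0$. By Proposition~\ref{boundary}, each subsequential limit has vertical limit $0$ at every good parameter. It is therefore identically $0$, by Theorem~\ref{privalov}. This shows that the maps $\psi_{n,t}|_\R$ are equicontinuous, uniformly for $t$ in compact sets.

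As $\psi_{n,t}(0)=0$, a subsequence of the functions $\psi_{n,t}(x)$ converges locally uniformly on $\HH\times\R$. The maps $\tau_n:\HH\to\HH$ are bounded at some point by Lemma~\ref{area}, so we may assume that they converge to a finite function $\tau$. By \eqref{glue}, $\psi_{n,t}$ then converges uniformly on both edges of $S_t$. By the maximum principle it converges uniformly on $S_t$, to a map $\psi_t$.

Properties (1) and (2) are immediate, and (3) follows from Proposition~\ref{boundary}. The map $\psi_t$ is nonconstant by (1), so (4) follows from Hurwitz's theorem and the injectivity of $\psi_{n,t}$ on the closed strip.

Now suppose that $a<b<a+1$ and that $\mu_t([a,b])=0$ for a set of good $t$ of positive measure. By (3) and Theorem~\ref{privalov}, $\psi_t(x)=\psi_t(a)$ for all $x\in[a,b]$ and all $t\in\HH$. By the reflection principle $\psi_t$ is then constant, which is absurd. This proves the last assertion of the proposition.

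For any $a<b$, it follows from that assertion and (3) that $t\mapsto\psi_t(b)-\psi_t(a)$ is not identically zero. It is a limit of nonvanishing functions, so it never vanishes. This proves (5).
\end{proof}

Thus each $\Gamma_t$ is a Jordan curve through $\infty$. We say that such a curve is \emph{$\epsilon$-flat} if every finite subarc, with endpoints $p$ and $q$, lies within $\epsilon|p-q|$ of the segment $[p,q]$. Let $\omega(t)$ denote the harmonic measure of $\R\setminus E$ seen from $t\in\HH$.

\begin{prop}\label{flat}
There are universal constants $c,C>0$ such that $\Gamma_t$ is $C\omega(t)$-flat whenever $\omega(t)\le c$.
\end{prop}
\begin{proof}
For $x_1<x_2<x_3$ and $t\in\HH$, set
$$R=\frac{\psi_t(x_2)-\psi_t(x_1)}{\psi_t(x_3)-\psi_t(x_1)}\in\C\setminus\{0,1\}.$$
The space of all $(t,x_1,x_2,x_3)$ is convex, and $R=1/2$ on the connected subset where $x_2-x_1=x_3-x_2=1$. So there is a continuous lift $T$ with values in $\HH$, such that $\lambda\circ T=R$ and $T=i$ on that subset. It is holomorphic in $t$.

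Fix the triple. By Proposition~\ref{welding}, almost every $t_0\in E$ is good and gives positive mass to both $[x_1,x_2]$ and $[x_2,x_3]$. For such a $t_0$, slide $x_1$ monotonically to $x_2-1$ and $x_3$ to $x_2+1$. Along this path the two masses stay bounded away from $0$ and $\infty$. Property (3) shows that, for $t=t_0+i\delta$ and $\delta\to0$, the corresponding path of values of $R$ converges uniformly to a path in $(0,1)$ ending at $1/2$. The lifted paths all end at $i$, so they converge to a path in the imaginary axis.

Consequently, for our fixed triple, the harmonic function $\arg T-\pi/2$ has vertical limit $0$ almost everywhere on $E$. Its absolute value is less than $\pi/2$, so the Poisson formula gives
$$|\arg T(t)-\pi/2|\le\frac\pi2\,\omega(t).$$
When $\omega(t)$ is small, $T(t)$ is therefore within hyperbolic distance $O(\omega(t))$ of the imaginary axis. Applying $\lambda$, we see that $R$ is within spherical distance $O(\omega(t))$ of $[0,1]$, and hence within Euclidean distance $O(\omega(t))$ of it. The constants do not depend on the triple.
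\end{proof}

The last ingredient says that a conformal parametrization of a flat curve is almost affine.

\begin{lm}\label{affine}
Let $\Gamma_j$ be $\epsilon_j$-flat curves, with $\epsilon_j\to0$. Let $u_j$ be continuous on $\{0\le\im z<L_j\}$ and conformal in the interior, with $L_j\to\infty$. Suppose that $u_j$ maps $\R$ homeomorphically onto $\Gamma_j$, maps the interior into the complement of $\Gamma_j$, and fixes $0$ and $1$. Then, for real numbers $r_j$ and $r$,
$$r_j\to r\quad\Longleftrightarrow\quad u_j(r_j)\to r .$$
The same holds for maps defined on $\{-L_j<\im z\le0\}$.
\end{lm}
\begin{proof}
Let $\Phi_j$ be the conformal map from $\HH$ onto the side of $\Gamma_j$ containing the image of the open strip, normalized by $\Phi_j(0)=0$, $\Phi_j(\infty)=\infty$ and $|\Phi_j^{-1}(1)|=1$. For large $j$ it extends to a $K$-quasiconformal homeomorphism of $\C$, with $K$ universal.

By reflection, $v_j=\Phi_j^{-1}\circ u_j$ extends to a univalent function on $\{|\im z|<L_j\}$ which is increasing on $\R$. In particular $v_j(1)=1$, and so $\Phi_j(1)=1$. The univalent functions $v_j$ fix $0$ and $1$, so they form a normal family on every bounded disk containing these points. Each limit is a univalent entire function fixing $0$ and $1$. Hence $v_j$ converges locally uniformly to the identity.

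Each subsequential limit $\Phi$ of the $\Phi_j$ is a homeomorphism of $\C$, conformal on $\HH$ and fixing $0$ and $1$. Flatness gives $\Phi(x_2)\in[\Phi(x_1),\Phi(x_3)]$ whenever $x_1<x_2<x_3$. Thus $\Phi(\R)=\R$, and $\Phi$ is the identity on $\overline\HH$. Along the subsequence, $\Phi_j^{\pm1}\to\Phi^{\pm1}$ locally uniformly on $\C$. The equivalence follows, since $u_j=\Phi_j\circ v_j$ and $v_j$ is increasing on $\R$.

For the last assertion, apply this to $\overline{u_j(\bar z)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Assume that $|E|>0$. By Corollary~\ref{nonsingular}, $f$ is not singular. To see that $f$ is symmetric, take any sequences $x_j\in\R$ and $s_j\to0^+$, and put
$$\sigma_j=f(x_j+s_j)-f(x_j),\qquad r_j=\frac{f(x_j)-f(x_j-s_j)}{\sigma_j}.$$
We must show that $r_j\to1$.

Let $t_0$ be a density point of $E$, and set $\delta_j=\sqrt{\max(s_j,\sigma_j)}$ and $t_j=t_0+i\delta_j$. Then $\delta_j\to0$, so $\omega(t_j)\to0$. By Proposition~\ref{flat}, the curves $\Gamma_{t_j}$ are $\epsilon_j$-flat with $\epsilon_j\to0$. Let $A_j$ be the complex affine map sending $\psi_{t_j}(x_j)$ to $0$ and $\psi_{t_j}(x_j+s_j)$ to $1$. Define
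\begin{align*}
u_j(z)&=A_j\bigl(\psi_{t_j}(x_j+s_jz)\bigr),&&0\le\im z<\delta_j/s_j,\\
\tilde u_j(z)&=A_j\bigl(\psi_{t_j}(f(x_j)+t_j+\sigma_jz)-\tau(t_j)\bigr),&&-\delta_j/\sigma_j<\im z\le0.
\end{align*}
By Proposition~\ref{welding}, both sequences satisfy the hypotheses of Lemma~\ref{affine} for the curves $A_j(\Gamma_{t_j})$. The gluing relation at the point $x_j-s_j$ reads
$$\tilde u_j(-r_j)=u_j(-1).$$
The lemma applied to $u_j$ shows that the right side tends to $-1$. The lemma applied to $\tilde u_j$ then gives $r_j\to1$.
\end{proof}

\section{Complementary results}\label{sec:complementary}
We finish with the remaining statements of the introduction.

\begin{proof}[Proof of Theorem~\ref{typical}]
We may assume that $|E|>0$. Absolute continuity and the formula for $\rho'$ are Theorem~\ref{density}. Apply the last assertion of Proposition~\ref{welding} to the countably many intervals with rational endpoints. It shows that $h_t$ is strictly increasing for almost every $t\in E$, and so is a homeomorphism.

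Finally, let $N\subset\R$ be a Borel null set, and let $A=E\cap\rho^{-1}(N)$. Since $\rho'\ge1$ almost everywhere on $E$, and $\rho$ pushes the measure $d\rho$ forward to Lebesgue measure,
$$|A|\le\int_A\rho'(t)\,dt\le\int_{\rho^{-1}(N)}d\rho=|N|=0.$$
Now take $N$ to be the set of Liouville numbers.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{random}]
The Dubins--Freedman homeomorphism $f$ is almost surely singular \cite{DF}; see also \cite{DMW}. For each singular $f$, Theorem~\ref{main} shows that $f+t$ has rational rotation number, and hence a periodic orbit, for almost every $t$. The rotation is uniform and independent of $f$, so Fubini's theorem applies. The order of composition is immaterial, because $x\mapsto f(x+t)$ is conjugate to $f+t$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{local}]
By Theorem~\ref{main}, it suffices to check that a symmetric $f$ satisfies neither condition. For (2) this is immediate from the definition. For (1), put $\Delta(s)=f(x_0+s)-f(x_0)$. Symmetry gives $\Delta(2s)/\Delta(s)\to2$ as $s\to0^+$. Hence $\log\Delta(2^{-k})/\log2^{-k}\to1$, and by monotonicity $\log\Delta(s)/\log s\to1$.

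If $f$ is $C^{1+\alpha}$ and is not a diffeomorphism, then $f'(x_0)=0$ at some point $x_0$. There $\Delta(s)=O(s^{1+\alpha})$, so (1) holds.
\end{proof}

\end{document}
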